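# The refined holomorphic anomaly equation and conifold gap for Nekrasov partition functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Huang–Klemm and Krefl–Walcher for the Nekrasov partition function of SU(r) gauge theory. The result holds in four and five dimensions, for every r, with up to 2r−2 flavours, and for arbitrary ε₁, ε₂. The coefficients of the ε-expansion converge, are quasi-modular on the Seiberg–Witten family, and satisfy the refined holomorphic anomaly equation and the full two-parameter conifold gap. These properties, with decay at weak coupling, determine them recursively. We also prove that at ε₁+ε₂=0 the pure four-dimensional free energies are those of topological recursion on the Seiberg–Witten curve.

## 1. Introduction

### 1.1 The problem and earlier results

Borot, Chidambaram and Umer [BCU] proved that at ε₁+ε₂=0 the Gaiotto vector is computed by topological recursion on a genus-zero "half" of the Seiberg–Witten curve. Its squared norm is the Nekrasov partition function [N1]. They left open whether the partition function itself is computed on the full curve, and what happens at finite energy scale for general ε₁, ε₂.

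For general parameters, the expected description of the partition function dates from 2010 [HK, KW]. It consists of quasi-modularity, a refined anomaly equation, and a gap at singular curves. To my knowledge, the best previous results are these.

* The leading coefficient is the Seiberg–Witten prepotential [NO, NY]. The next one is known for pure SU(2) [NY].
* At ε₁+ε₂=0, toric Calabi–Yau threefolds are governed by topological recursion [EO2, FLZ], which satisfies the anomaly equation [EMO]. The unrefined gap was proved for local P² in [Br] and for toric mirror curves in [FCCZ].
* Brini and Schuler [BS] proved quasi-modularity, the anomaly equation and the leading conifold term for refined Gromov–Witten invariants of local P². They leave the full gap and the general comparison with refined sheaf counts open.
* At ε₂=0, the anomaly equation and the gap for local P² are proved in [BFGW] and [Li].
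* Sun [Su] studied the consistency of the refined anomaly equation with the blowup equations.

### 1.2 The partition function

We treat two cases together:

$$\text{4d: } z(x)=x,\ [x]=x;\qquad \text{5d: } z(x)=e^x,\ [x]=2\sinh(x/2).$$

Write $\partial=d/dx$, $\dot z=\partial z$, $\wp(x)=[x]^{-2}$ and $\mathcal P_d=\dot z\cdot\mathbb C[z]_{\le d-2}$. Put $\epsilon=\epsilon_1+\epsilon_2$, $\hbar=-\epsilon_1\epsilon_2$, and

$$\mathcal S=\prod_{i=1,2}\frac{\sinh(\epsilon_i\partial/2)}{\epsilon_i\partial/2},\qquad \mathcal S^{-1}=\sum_k c_k\partial^k,\qquad 2\cosh(\epsilon\partial/2)\,\mathcal S^{-1}=\sum_k c_k'\partial^k .$$

A subscript $k$ denotes the part of degree $k$ in $(\epsilon_1,\epsilon_2)$. Both $c_k$ and $c'_k$ vanish for odd $k$.

Fix $r\ge2$, numbers $a_1,\dots,a_r$ with distinct $z(a_\alpha)$, and $P\in\mathcal P_{2r}$. For an $r$-tuple of partitions $\lambda$, the box $(i,j)\in\lambda_\alpha$ has centre $x_\square=a_\alpha+(i-\frac12)\epsilon_1+(j-\frac12)\epsilon_2$. Let $N=\sum e^{a_\alpha}$, $M=\sum e^{x_\square}$ and $E=4\sinh(\epsilon_1/2)\sinh(\epsilon_2/2)$, and let $*$ negate exponents. The tangent weights $\tau$ of the instanton moduli space at $\lambda$ are given by

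$$\sum e^\tau=e^{\epsilon/2}(NM^*+N^*M-EMM^*).$$

Define

$$\mu(\lambda)=\prod_{\square}\frac{(-1)^rP(x_\square)}{\prod_\alpha\dot z(x_\square+a_\alpha)}\ \prod_\tau\frac1{[\tau]},\qquad F^{\rm inst}=\hbar\log\sum_\lambda\mu(\lambda).$$

The polynomial $P$ encodes the instanton parameter, the masses and the Chern–Simons level. The pure 4d theory has $P=q=\Lambda^{2r}$. For $k\ge2$, add the usual perturbative term:

$$F_k=F_k^{\rm inst}+c_k\sum_\alpha(\partial^{k-2}\log P)(a_\alpha)-c'_k\sum_{\alpha<\beta}\partial^{k-2}\log[x]\Big|_{x=a_\alpha-a_\beta}.\tag{1}$$

Everything is invariant under translation of $x$, with a corresponding rescaling in 5d. So we take $\sum a_\alpha=0$ unless stated otherwise.

### 1.3 The curve

The Seiberg–Witten curve $\Sigma$, of genus $r-1$, is

$$y^2-Ty+P=0,\qquad T=T_0+\dot z\sum_{i=1}^{r-1}u_iz^{i-1},$$

with $T_0=z^r$ in 4d and $T_0=z^r+(-1)^r$ in 5d. Let $\sigma$ be its involution, and put $\bar y=T-y$ and $s=y-\bar y$. Then $s^2=T^2-4P$, and we write $\Delta$ for the discriminant of this polynomial. The forms $\eta_i=\partial_{u_i}\log y\,dx=z^{i-1}dz/s$ are a basis of $H^{1,0}=\mathcal P_r\,dx/s$.

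A *frame* is a Lagrangian $L\subset H^1(\Sigma,\mathbb C)$ complementary to $H^{1,0}$. Equivalently, it is a symmetric bidifferential $K_L$, with class in $L$, whose only pole is a double pole of biresidue 1 on the diagonal. Fix an algebraic reference $K_0$, for example Klein's, and write $K_L=K_0+\sum S^{ij}\eta_i\otimes\eta_j$. The space $\mathcal M$ of triples $(T,P,L)$ has coordinate ring

$$\mathcal R=\mathbb C[u,P,\Delta^{-1}][S^{ij}],$$

the ring of quasi-modular functions. A system of A-cycles defines a frame, namely the classes with zero A-periods.

Extend a frame by Gauss–Manin parallel transport. At fixed $P$, the map $\delta T\mapsto[\delta\log y\,dx]\in H^1/L$ is the differential of a system of *flat coordinates*. For $\eta\in H^{1,0}$ we use two derivatives:

* $\nabla_\eta$ is constant in the flat coordinates, and has $\delta\log y\,dx=\eta$ at the given point;
* $\delta_\eta$ fixes the curve and moves $K_L$ in the direction $\eta\otimes\eta$.

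Finally we describe *weak coupling*. Put $Y_\emptyset=\prod(z-z(a_\alpha))$. Choose small disjoint discs $\mathbb D_\alpha$ about the $z(a_\alpha)$, and let $O\subset\mathbb P^1$ be the complement of slightly smaller closed discs. For small $P$ and $T$ near $Y_\emptyset$, the preimage of $O$ has two sheets $O_\pm$, with $y\approx T$ on $O_+$. Let $A_\alpha$ be the lift of $\partial\mathbb D_\alpha$ to $O_+$, and let $L_A$ be the resulting frame. The equations

$$a_\alpha=\frac1{2\pi i}\oint_{A_\alpha}x\,d\log y$$

determine a holomorphic $T(a,P)$ with $T(a,0)=Y_\emptyset$. This follows from the implicit function theorem, since an element of $\mathcal P_r$ vanishing at all the $a_\alpha$ is zero.

### 1.4 Results

**Theorem A.** *The following hold in 4d and 5d, for every $r\ge2$.*

1. **Convergence.** *$F^{\rm inst}=\sum_{k\ge0}F_k^{\rm inst}$, and all $F^{\rm inst}_k$ converge on one neighbourhood of $P=0$.*

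2. **Quasi-modularity.** *For $k\ge3$ there is a unique $\mathcal F_k\in\mathcal R[\epsilon_1,\epsilon_2]$ with $F_k=\mathcal F_k(T(a,P),P,L_A)$. Moreover*
$$F_2=c_2\log\Delta-\tfrac\hbar2\log\det(\partial a/\partial u)+f,$$
*where $f$ is a polynomial in $(u,P)$, constant in 4d. Define $\mathcal F_2$ in any frame by this formula, using the flat coordinates of that frame.*

3. **Anomaly equation.** *For $k\ge3$, with $\mathcal F_1=0$,*
$$\delta_\eta\mathcal F_k=\frac\hbar2\nabla_\eta^2\mathcal F_{k-2}+\frac12\sum_{i+j=k,\ i,j\ge2}\nabla_\eta\mathcal F_i\,\nabla_\eta\mathcal F_j .$$

4. **Gap.** *Suppose that the only multiple root of $T^2-4P$ is one double root, at which $P\ne0$. On nearby curves let $C$ be the small vanishing cycle, and put $a_D=\frac1{2\pi i}\oint_C\log y\,dx$. Let $L$ be the frame of any system of A-cycles containing $C$. Then for all $k\ge2$,*
$$\mathcal F_k(T,P,L)=c_k\Big(\frac{d}{da_D}\Big)^{k-2}\log a_D+\text{holomorphic}.$$

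5. **Direct integration.** *For $k\ge3$, the Taylor coefficients of $F_k^{\rm inst}$ in $P$ tend to zero as $a\to\infty$ along generic real rays. This property and parts 2–4 determine all $\mathcal F_k$ from $\mathcal F_2$. In particular $\mathcal F_k=0$ for odd $k$.*

For $r=2$, the generator $S$ is the Eisenstein series $E_2$ up to modular terms, and part 3 is equation (2.6) of [HK]. In 5d with $r=2$, the choices $P=qz^2$ and $P=qz$ give the refined topological strings on local $\mathbb P^1\times\mathbb P^1$ and local $\mathbb F_1$ [IKV].

**Theorem B.** *Consider the pure 4d theory with $\epsilon_1=-\epsilon_2=h$, and let $g\ge2$. Then $h^{-2g}F_{2g}$ is the genus-$g$ free energy of topological recursion on $(\Sigma,\,x,\,\log y\,dx,\,K_{L_A})$. For generic $a$ it is also that of $(\Sigma,\,y,\,-x\,d\log y,\,K_{L_A})$.*

The second spectral curve is the Seiberg–Witten curve as presented in [BCU].

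Following [IKV], we define the refined series of local $\mathbb P^2$ by blowing down $\mathbb F_1$. In 5d take $r=2$, $P=qz$, $e^{a_1}=1$ and $e^{a_2}=w$. Expand $F_k$ in $q$ and then in $w$. Let $F_k^{\mathbb P^2}$ be the sum of the terms $q^dw^0$ with $d\ge1$.

**Theorem C.** *For $k\ge3$, up to a constant, $F_k^{\mathbb P^2}$ is a quasi-modular function for the family $y^2-(z^2+uz)y+qz=0$. It is regular on all smooth members, including the orbifold point $u=0$, and satisfies the anomaly equation and the gap.*

All statements hold order by order in $\epsilon_1,\epsilon_2$. I do not treat more than $2r-2$ flavours, and I do not compare Theorem C with the invariants of [BS].

**Method and credit.** The starting point is Nekrasov's qq-character equation [N2], used as a loop equation as in [BGG]. Its solution has poles on antidiagonals, as in refined topological recursion [CE, KO, Os]. The anomaly equation comes from the linearity of the loop equation in the partition function, which realises the wave-function picture of [ABK]. For the gap, we add matter. The discriminant is then irreducible and passes through weak coupling, where the gap can be read off from (1).

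## 2. The loop equations

### 2.1 Derivation

Taking products over the addable and removable boxes of $\lambda$, define

$$Y_\lambda(x)=\frac{\prod_{\rm addable}\big(z(x)-z(x_\square-\epsilon/2)\big)}{\prod_{\rm removable}\big(z(x)-z(x_\square+\epsilon/2)\big)} .$$

Its zeros and poles are the exponents of $U_\lambda=N-EM$. Hence

$$\log Y_\lambda=\log Y_\emptyset-\hbar\sum_\square G(x-x_\square),\qquad G=\mathcal S\wp.\tag{2}$$

Adding a box changes the tangent character by $e^{\epsilon/2}(U_\lambda e^{-x_\square}+U^*_{\lambda+\square}e^{x_\square})$, in which two zero weights cancel. This gives

$$\frac{\mu(\lambda+\square)}{\mu(\lambda)}=-\lim_{x\to x_\square}\frac{P(x)}{Y_\lambda(x-\epsilon/2)\,Y_{\lambda+\square}(x+\epsilon/2)}.\tag{3}$$

So the poles at box centres cancel in the $\mu$-average of $Y_\lambda(x+\epsilon/2)+P(x)/Y_\lambda(x-\epsilon/2)$. This is Nekrasov's equation.

Let $W_n$ be $\hbar^{1-n}$ times the joint cumulant of $\log Y_\lambda$ at $n$ points $p_j$, with coordinates $x_j$. Take variables $t_j$ with $t_j^2=0$. By (2), inserting $\exp(\hbar^{-1}\sum t_j\log Y_\lambda(x_j))$ replaces $P$ by $Pe^{-\sum t_jG(x-x_j)}$. We therefore set

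$$Y_\pm(p)=\exp\sum_{m\ge1}\sum_{J}\frac{(\pm1)^m\hbar^{m-1}}{m!}\,t_J\,W_{m+|J|}(p,\dots,p,p_J),$$

$$\chi=e^{\epsilon\partial/2}Y_++P\,e^{-\sum t_jG(x-x_j)}\,e^{-\epsilon\partial/2}Y_-,\tag{4}$$

where $J\subset\{1,\dots,n\}$ and $t_J=\prod_{j\in J}t_j$. Let $\mathfrak d$ be the polar divisor of $dx$, which is $2\infty$ in 4d and $0+\infty$ in 5d. At each order in $P$ and $\epsilon_i$, the function $\chi$ is rational in $z$, with poles only on $\mathfrak d$ and at the $z(p_j)$.

### 2.2 The equations on the curve

Let $\mathfrak d_\pm$ be the lifts of $\mathfrak d$ on which $s/T=\pm1$. Let $\mathcal Z\subset\Sigma$ consist of the ramification points, the zeros of $y$, and $\mathfrak d_-$. We look for $W_n=\sum_{k\ge0}W_{n,k}$ on $\Sigma^n$, with $W_{1,0}=\log y$ and all other terms meromorphic, such that:

* **(L1)** For $(n,k)\ne(1,0)$, the form $W_{n,k}\,dx_1$ has poles only along $p_i\in\mathcal Z$ and $p_i=\sigma p_j$.
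* **(L2)** Each coefficient of $\chi$ is a rational function of $z(p)$, with poles only on $\mathfrak d$ and at the $z(p_j)$.
* **(L3)** For $(n,k)\neq(1,0)$, the A-periods of $W_{n,k}\,dx_1$ vanish.

For $n+k>0$, the degree-$k$ coefficient of $t_1\cdots t_n$ in $\chi$ has the form

$$s\,W_{n+1,k}(p,p_1,\dots,p_n)+R(p),$$

where $R$ involves only $W_{m,l}$ with $m+l<n+1+k$. All inductions below are on this sum. Each monomial of $R$ contains each $p_j$ in exactly one factor. That factor is an $x$-derivative, possibly of order zero, of $\wp(x-x_j)$ or of some $W_{m,l}(p,\dots,p,p_J)$.

**Lemma 1.** *There is at most one solution, on $\Sigma$, on $O_+$, or on $O_+\sqcup O_-$. A first-order deformation $\dot W$ at fixed $P$, all of whose terms satisfy (L1) and which preserves (L2), is determined by its A-periods.*

*Proof.* The first discrepancy has the form $\chi'/s$ with $\chi'$ rational. By (L1), $\chi'$ has no pole at $z(p_j)$, and $\chi'dx/s$ is holomorphic on $\mathfrak d_+$. Thus $\chi'\in\mathcal P_r$, and the A-periods force $\chi'=0$. ∎

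Define

$$\Omega(p,p_1,\dots,p_n)=\frac{\dot z(p)}{s(p)}\sum_{p'\in\{p,p_1,\dots,p_n\}\cup\mathfrak d_+}\operatorname*{Res}_{p'}\frac{R(p')\,dx'}{z(p)-z(p')}.\tag{5}$$

Our recursion is

$$W_{n+1,k}\,dx=\Omega\,dx-(\text{the holomorphic differential with the same A-periods}).\tag{6}$$

**Proposition 2.** *The recursion gives a solution on $O_+$. It is holomorphic for $P$ in a neighbourhood of $0$ independent of $n$ and $k$. Its Taylor series in $P$ is the system of cumulants. In particular it is symmetric.*

*Proof.* On $O_+$, the sum of residues in (5) equals $-\frac1{2\pi i}\sum_\alpha\oint_{A_\alpha}$. So $\Omega\,dx$ is holomorphic on $O_+$ in all variables, and in $P$. Moving the contours past $p$ shows that $s\Omega+R$ extends holomorphically into the discs. This proves (L2).

Put $P=qP_0$ and $\epsilon_i=he_i$, with $e_i$ generic. At $q=0$ both systems have $W_1=\log Y_\emptyset$ and $W_n=0$ for $n>1$. For the recursion this follows from Lemma 1.

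We have $\mu(\lambda)=O(h^{-2|\lambda|})$. By (2), the $q^d$ coefficient of the normalised cumulant $W_n$ is therefore $O(h^{2-2d})$ for every $n$. If the two systems differ, take the least order in $q$ at which they do, and then the least order in $h$ over all $n$. By (4), the difference at this order is $\chi'/Y_\emptyset$, and $\chi'\in\mathcal P_r$ as in Lemma 1. In both systems, $W_n-\delta_{n1}\log Y_\emptyset$ has zero A-periods. Hence $\chi'=0$, a contradiction. ∎

### 2.3 Varying P

Let $\Gamma\subset O_+$ lift the boundary of a disc that contains all the $\mathbb D_\alpha$ and avoids $\mathfrak d$. Suppose $v=\delta\log P$ is holomorphic in this disc, with primitive $V$. Put

$$\ell_v(f)=-\frac1{2\pi i}\oint_\Gamma V\,\mathcal S^{-1}f\,dx .$$

By (2), $\ell_v(\log Y_\lambda-\log Y_\emptyset)=\hbar\sum v(x_\square)$. So at fixed $a$,

$$\delta W_n=\ell_vW_{n+1},\qquad \delta F^{\rm inst}=\ell_v(W_1-\log Y_\emptyset).\tag{7}$$

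Taking $v=1$ and using Proposition 2 proves **part 1 of Theorem A**. Integration by parts gives $(\ell_v\log Y_\emptyset)_k=c_k\sum_\alpha\partial^{k-2}v(a_\alpha)$ for $k\ge2$. Therefore

$$\delta F_k=(\ell_vW_1)_k\qquad(k\ge2).\tag{8}$$

## 3. Continuation to the whole curve

In Sections 3–5, at weak coupling, we take $P=qP_0$, where $P_0$ has no zeros in the discs and $q\neq0$ is small. The resulting identities extend analytically to all small $P$ with $\Delta\neq0$.

**Lemma 3.** *The solution extends to $\Sigma^n$ and satisfies (L1)–(L3). For $n\ge2$, the form $W_{n,k}\,dx_i$ has no residues in $p_i$.*

*Proof.* By induction, $\Omega$ is meromorphic on $\Sigma^{n+1}$, and $R\,dx_j$ has no residues in $p_j$. Taking residues at $p'\ne p_j$ in (5) preserves this property. The residue at $p'=p_j$ is a sum of terms

$$\operatorname*{Res}_{p'=p_j}\wp^{(i)}(x'-x_j)f(p')\,dx'=(-1)^i\partial_{x_j}^{i+1}f(p_j),\tag{9}$$

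with $f$ independent of $p_j$. So $\Omega\,dx_j$ has no residues in $p_j$.

Fix $p_2,\dots,p_n$. On $O_+$ we have $W_{n+1,k}=\Omega+\sum f_i(p_1)\eta_i(p)/dx$. Symmetry expresses $\Omega(p,p_1)-\Omega(p_1,p)$ as a finite sum of products of functions of one variable. Evaluating at $r-1$ generic points shows that these functions are meromorphic on $\Sigma$. So the difference has no pole on $p=\sigma p_1$. By the first paragraph, $\Omega\,dx$ has no residue at $p=\sigma p_1$, and likewise none at any $\sigma p_j$.

The A-contours can therefore be moved across the $\sigma p_j$. The A-periods of $\Omega\,dx$ are thus meromorphic on $\Sigma^n$ and have no residues in the $p_j$. Formula (6) now extends $W_{n+1,k}$. By (5) it satisfies (L2), and it satisfies (L1) in the first variable. Symmetry gives the remaining claims. ∎

**Locality.** Formulas (5)–(6) use lower terms only near their arguments, near $\mathfrak d_+$, and on the normalising contours. Suppose a family of curves degenerates away from these sets, and the period matrix of $\mathcal P_r\,dx/s$ on the contours stays invertible. Then, by induction, the $W_{n,k}$ stay holomorphic in the parameters away from the degeneration and from the poles in (L1).

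The first two terms are

$$W_{1,1}=-\frac\epsilon2\,\partial\log\frac sy,\qquad W_{2,0}=\frac{K_{L_A}}{dx_1dx_2}-\wp(x_1-x_2).\tag{10}$$

Indeed, the corresponding coefficients of $\chi$ are $\frac\epsilon2\partial T$ and $s(W_{2,0}+\wp/2)-T\wp/2$, and $W_{2,0}+\wp/2$ is odd under $\sigma$.

By locality, the terms other than $\log y$ are holomorphic at $q=0$ on $O_+\sqcup O_-$. Write $x^\pm$ for the two lifts of $x$. As $q\to0$, the solution becomes

$$\begin{gathered}W_1(x^+)=\log Y_\emptyset(x),\qquad W_1(x^-)=\log\frac{P(x+\epsilon/2)}{Y_\emptyset(x+\epsilon)},\\ W_2(x_1^+,x_2^-)=-G(x_1-x_2-\epsilon/2),\end{gathered}\tag{11}$$

with all other components zero, up to symmetry. To check this, substitute in (4). On both sheets the limit is

$$\chi=Y_\emptyset(x+\epsilon/2)\exp\Big(-\sum_{p_j\in O_-}t_jG(x-x_j)\Big),$$

and the proof of Lemma 1 applies.

Call a function $f$ *exact on $p_1=\sigma p_2$* if, near a generic point of this divisor, $f=\partial_{x_1}\partial_{x_2}g$ with $g$ meromorphic. This is a linear differential condition on the polar part of $f$. It is preserved by differentiation and integration in other variables.

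Suppose $f$ has this property and has no residues. Then its integrals along two transverse paths, one in $p_1$ and one in $p_2$, commute. Away from the crossings with the antidiagonal, this is Fubini's theorem. On a small square about a crossing, both iterated integrals equal the alternating sum of $g$ at the corners.

**Lemma 4.** *(a) For $n\ge2$ and $(n,k)\ne(2,0)$, the function $W_{n,k}$ is exact on every antidiagonal. (b) For $k\ge2$, the form $W_{1,k}\,dx$ has no residues.*

*Proof.* (a) First consider $W_{n+1,k}(p,p_1,p_2,\dots)$, with at least three arguments. By symmetry it suffices to treat $p_1=\sigma p_2$. A monomial of $R$ is singular there only if one factor contains both points. That factor has at least three arguments, so it is exact by induction.

The operations in (5)–(6) preserve exactness, except possibly for the residues at $p_1$ and $p_2$. By (9), the residue at $p_1$ is an $x_1$-derivative of a function without residues in $p_2$. So it is exact too, and the same holds at $p_2$.

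For two arguments, $q\partial_qW_{2,k}=\ell_1W_{3,k}$ is exact. So it suffices to look at $q=0$. For $k\ge1$, (11) gives a multiple of $\wp^{(k)}(x_1-x_2)$, which is exact.

(b) Move $\Gamma$ outwards. Then $\ell_1$ becomes a residue at $\infty_+$ in 4d, and $\pm\int_{0_+}^{\infty_+}dx$ in 5d. In this form, $q\partial_qW_{1,k}(p)=\ell_1W_{2,k}(p,\cdot)$ continues to all $p\notin\mathcal Z$. Integrate $p$ around a pole and exchange the integrals using (a). By Lemma 3, every residue of $W_{1,k}\,dx$ is independent of $q$.

For $k\ge2$, (11) shows that $W_{1,k}$ at $q=0$ is the derivative of a rational function on each sheet. Hence the residues over $O$ vanish, and the residues at the two ramification points over $\mathbb D_\alpha$ sum to zero. These two points are exchanged when $q$ circles $0$. Their residues are therefore equal, and both vanish. ∎

## 4. Special geometry to all orders

Choose a symplectic basis $A_i,B_i$ for $i<r$, lying over the interior of $\Gamma$. Put

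$$\mathsf A_if=-\frac1{2\pi i}\oint_{A_i}f\,dx,\qquad \mathsf B_if=-\oint_{B_i}f\,dx,\qquad D_i=\partial_{a_i}-\partial_{a_r}.$$

**Proposition 5.** *We have $D_iW_n=\mathsf B_iW_{n+1}$ for $n\ge1$, and $D_iF_k=\mathsf B_iW_{1,k}$ for $k\ge2$.*

*Proof.* Add a source $t_0$ at $p_0$ in (4), take its coefficient, and apply $\mathsf B_i$ in $p_0$. The term $G(x-x_0)\,dx_0$ is exact and drops out. By Lemma 3, the contour can avoid all moving poles. So $\mathsf B_iW_{n+1}$ is a first-order deformation as in Lemma 1, and so is $D_iW_n$.

Applying $\mathsf A_l$ to either gives $\delta_{il}\delta_{n1}$. For $\mathsf B_iW_{n+1}$ this follows from (10) and Lemma 4(a). The first identity follows.

For the second, we allow any value of $\sum a_\alpha$. Let $D_{\alpha\beta}=\partial_{a_\alpha}-\partial_{a_\beta}$, and let $\mathsf B_{\alpha\beta}$ be the corresponding period. Fix a loop and branches of the logarithms, and set

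$$\mathcal E=\mathsf B_{\alpha\beta}W_1-D_{\alpha\beta}F^{\rm inst}-\int_{a_\beta}^{a_\alpha}\mathcal S^{-1}\log P\,dx .$$

By (7) and the first identity,

$$\delta\mathcal E=\ell_v(D_{\alpha\beta}\log Y_\emptyset)-\int_{a_\beta}^{a_\alpha}\mathcal S^{-1}v\,dx=0 .$$

Fix $k\ge2$ and put $\psi=c'_k\partial^{k-1}\log[x]$. The quantity we must show to be zero is

$$H_{\alpha\beta}:=\mathsf B_{\alpha\beta}W_{1,k}-D_{\alpha\beta}F_k=\mathcal E_k+\sum_{\gamma\ne\alpha}\psi(a_\alpha-a_\gamma)-\sum_{\gamma\ne\beta}\psi(a_\beta-a_\gamma).\tag{12}$$

It is independent of $P$. By Lemma 4(b) and (L3), it is independent of the choice of loop, and $H_{\alpha\beta}+H_{\beta\gamma}=H_{\alpha\gamma}$.

We now compare with rank $r+1$, denoted by primes. Add a parameter $b=a_{r+1}$ and take $P'=P\cdot(z-z_1)(z-z_2)$. Keep the loop and the integration path over a disc that avoids $\mathbb D_{r+1}$ and the zeros of $P'$. By locality, $\mathcal E'$ remains holomorphic, hence constant, as $z_1,z_2$ move to $z(b)$. We may therefore substitute $z_{1,2}=z(b\pm\epsilon/2)$.

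By (3), every tuple with $\lambda_{r+1}\ne\emptyset$ now has weight zero, and the other tuples keep their rank-$r$ weights. Thus $F'^{\rm inst}=F^{\rm inst}$ and $W_1'=W_1+\log(z-z(b))$. The last term has zero period on the loop. It follows that

$$\mathcal E'_k=\mathcal E_k-\psi(a_\alpha-b)+\psi(a_\beta-b).$$

By (12), $H'_{\alpha\beta}=H_{\alpha\beta}$.

So $H_{\alpha\beta}=H(a_\alpha-a_\beta)$ for a single holomorphic function $H$, the same in every rank. The relation in rank three shows that $H$ is additive, hence linear. In 4d it is homogeneous of degree $1-k$, and in 5d it is $2\pi i$-periodic. Therefore $H=0$. ∎

## 5. Quasi-modularity and the anomaly equation

### 5.1 Arbitrary frames

**Lemma 6.** *The weak-coupling points $(T,P,L_A)$ are Zariski dense in $\mathcal M$. For $(n,k)\neq(1,0)$, the $W_{n,k}$ extend algebraically over $\mathcal M$, as a symmetric solution of (L1)–(L2). Except for $(n,k)=(1,1)$, the forms $W_{n,k}\,dx_1$ have no residues and have class in $L$.*

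*Proof.* The polynomial $T^2-4P$ ranges over all monic polynomials of degree $2r$ whose roots have sum $0$ in 4d, or product $1$ in 5d. The monodromy is therefore the full hyperelliptic monodromy, which has finite index in $\mathrm{Sp}_{2r-2}(\mathbb Z)$ [A]. A regular function vanishing at weak coupling vanishes, by analytic continuation, on all monodromy translates of $L_A$. These are Zariski dense in each fibre of $\mathcal M$.

Define $W_{1,1}$ by (10) in every frame, and continue by induction. Formula (5) is rational on the family and regular at the generic point of every fibre. The residues of $\Omega\,dx$ vanish at weak coupling by Lemmas 3 and 4, so they vanish identically.

The cohomology class of $\Omega\,dx$ is algebraic, because its pairings with algebraic differentials of the second kind are sums of residues. Subtract its $H^{1,0}$-component along $L$. The result agrees with (6) at weak coupling, so it is symmetric by density. Then (L1) and (L2) follow as in Lemma 3. ∎

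Near $L_A$, parametrise frames by symmetric matrices $\kappa$. Let $L_\kappa$ be the common kernel of the functionals $\mathsf A_i-\sum_j\kappa_{ij}\mathsf B_j$. Put

$$\Pi_j^0=\mathsf B_j\log y,\qquad \Pi_j^+=\sum_{k\ge2}\mathsf B_jW_{1,k},\qquad \Pi_j=\Pi^0_j+\Pi^+_j .$$

The omitted term $\mathsf B_jW_{1,1}$ is constant by (10). The flat coordinates of $L_\kappa$ are $a_i^\kappa=a_i-\sum_j\kappa_{ij}\Pi^0_j$, and $D_i$ now means $\partial/\partial a_i^\kappa$.

For $\xi\in\mathbb C^{r-1}$ write $D_\xi=\sum\xi_iD_i$, and similarly $\Pi_\xi$ and $\mathsf B_\xi$. On a fixed curve, the variation $\dot\kappa=\xi\otimes\xi$ is $\delta_\eta$ with $\eta=D_\xi\log y\,dx$.

**Lemma 7.** *At $\kappa=0$,*

$$\delta_\eta W_n=\frac\hbar2D_\xi^2W_n+\frac12\sum_{\substack{I\sqcup J=\{1,\dots,n\}\\ I,J\ne\emptyset}}D_\xi W_{|I|}(p_I)\,D_\xi W_{|J|}(p_J)+\Pi_\xi^+D_\xi W_n.\tag{13}$$

*Proof.* Deform $W$ by the right side, and put $\mathcal G=\sum_{J\ne\emptyset}t_JW_{|J|}(p_J)$. The binomial theorem gives

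$$(\log Y_\pm)^{\displaystyle\cdot}=\frac\hbar2\big(D_\xi^2\log Y_\pm+(D_\xi\log Y_\pm)^2\big)+(D_\xi\mathcal G+\Pi^+_\xi)\,D_\xi\log Y_\pm .$$

So $Y_+$ and $Y_-$ vary by the same linear operator, whose coefficients do not depend on $p$. Consequently

$$\dot\chi=\frac\hbar2D_\xi^2\chi+(D_\xi\mathcal G+\Pi_\xi^+)D_\xi\chi .$$

Thus (L2) is preserved, and (L1) is clear.

Applying $\mathsf A_l$ to the right side of (13) gives $\xi_lD_\xi W_{n-1}$ if $n\ge2$, and $\xi_l\Pi^+_\xi$ if $n=1$. By the definition of $L_\kappa$, the left side gives $\xi_l\mathsf B_\xi W_n$ and $\xi_l\Pi_\xi^+$ respectively. Proposition 5 and Lemma 1 finish the proof. ∎

### 5.2 A closed algebraic one-form

In the local coordinates $(a^\kappa,P,\kappa)$ on $\mathcal M$, define

$$\Theta=\sum_j\Pi_j\,da_j^\kappa+\ell_{d\log P}(W_1)+\frac12\sum_{i,j}(\hbar D_i\Pi_j+\Pi_i\Pi_j)\,d\kappa_{ij}.$$

Put $\theta_k=\Theta_k$ for $k\ge3$, and $\theta_2=\Theta_2+\frac\hbar2d\log\det(\partial a^\kappa/\partial u)$.

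**The forms $\theta_k$ are algebraic.** First let $\delta$ vary $(T,P)$ with $L$ parallel, and put $v=\delta\log P$. The differential

$$\nu=\delta\log\bar y\,dx=(\delta P/\bar y-\delta T)\,dx/s$$

has poles only at the zeros of $\bar y$ and on $\mathfrak d_+$. The form $\omega=(\mathcal S^{-1}W_1)_k\,dx$ has no residues, has class in $L$, and has poles only in $\mathcal Z$.

Apply the Riemann bilinear relation to $\nu$ and $\omega$, on $\Sigma$ with the part of $O_+$ outside $\Gamma$ removed. On the removed disc, both $\omega$ and $\nu-v\,dx=-\delta\log y\,dx$ are holomorphic. So the boundary term is given by $\ell_v$, and

$$\Theta_k(\delta)=\sum_j\Pi_{j,k}\,\delta a_j^\kappa+(\ell_vW_1)_k=-\sum_{p\in\mathcal Z}\operatorname*{Res}_{p}\ \omega\int\nu .$$

This is algebraic on $\mathcal M$, and regular unless $T$ and $P$ have a common zero. When $\delta P=0$ it is an intersection pairing of cohomology classes, so it is regular everywhere. The extra term in $\theta_2$ is the trace of the Gauss–Manin connection on $H^1/L$ in the basis $\eta_i$, which is also regular.

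Next consider $\delta_\eta$, for which $\delta_\eta a_i^\kappa=-\xi_i\Pi_\xi^0$. Substitution gives

$$\theta_2(\delta_\eta)=0,\qquad \theta_k(\delta_\eta)=\tfrac12\big(\hbar D_\xi\Pi_\xi^++(\Pi^+_\xi)^2\big)_k\quad(k\ge3).\tag{14}$$

These are regular algebraic functions, because $\Pi^+_\xi$ is the pairing just mentioned and the Gauss–Manin connection is algebraic.

**The forms $\theta_k$ are closed.** By Lemma 6, it suffices to check this at points with $\kappa=0$. By (8) and Proposition 5, the restriction of $\Theta_k$ to $\kappa=0$ is $dF_k$. It remains to check the components of $d\Theta$ that involve $d\kappa$.

Let $X_\xi$ be the derivative in the direction $\dot\kappa=\xi\otimes\xi$ at fixed $(a^\kappa,P)$. Put $\rho_\xi=\Theta(X_\xi)=\frac12(\hbar D_\xi\Pi_\xi+\Pi_\xi^2)$. By (13),

$$X_\xi W_1=\mathcal L_\xi W_1,\qquad \mathcal L_\xi=\tfrac\hbar2D_\xi^2+\Pi_\xi D_\xi .$$

By Proposition 5 and the symmetry of the period matrix, locally $\Pi_j=D_j\Phi$ for some series $\Phi$. The three components are as follows.

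* In the $a$-directions, $X_\xi\Pi_j=\mathcal L_\xi\Pi_j=D_j\rho_\xi$.
* In the $P$-directions, (7) and Proposition 5 give $\delta\Pi_\xi=\ell_vD_\xi W_1$. Hence $X_\xi\ell_vW_1=\ell_v\mathcal L_\xi W_1=\delta\rho_\xi$.
* In the $\kappa$-directions, the first item gives $X_{\xi'}\rho_\xi=\mathcal L_\xi\rho_{\xi'}$. This is symmetric in $\xi,\xi'$, because
$$\hbar\,\mathcal L_\xi\rho_{\xi'}=\tfrac14\hbar^4e^{-\Phi/\hbar}D_\xi^2D_{\xi'}^2e^{\Phi/\hbar}-\rho_\xi\rho_{\xi'} .$$

So $d\theta_k=0$.

### 5.3 Integration

A closed regular one-form on the complement of a hypersurface in affine space has the form $df+\sum m_i\,d\log h_i$. Here $f$ is regular, the $m_i$ are constants, and the $h_i$ define the components of the hypersurface. Apply this to $\theta_k$.

The discriminant is irreducible. Indeed, use $(u,T^2-4P)$ as coordinates. The locus $\Delta=0$ is then parametrised by $u$ and the irreducible space of roots with $z_1=z_2$ and with prescribed sum or product.

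Each other component lies in the locus where $T$ and $P$ have a common zero. Its equation depends on $u$, since for $P\ne0$ a generic $T$ has no zero in common with $P$. But $\theta_k(\nabla_\eta)$ is regular there. So neither a pole of $f$ nor a logarithm can occur along such a component. We obtain

$$\theta_k=df_k+m_k\,d\log\Delta,\qquad f_k\in\mathcal R[\epsilon_1,\epsilon_2].$$

Let $k\ge3$. At weak coupling, $F_k$ and $L_A$ are single-valued as $q$ circles $0$, whereas $\Delta$ vanishes at $q=0$. So $m_k=0$. Adjusting $f_k$ by a constant gives $\mathcal F_k$, which is unique by Lemma 6.

For $k=2$, (14) shows that $f_2$ is independent of the frame, and

$$F_2=f_2+m_2\log\Delta-\tfrac\hbar2\log\det(\partial a/\partial u).\tag{15}$$

For all $k\ge2$ we now have $\nabla_\eta\mathcal F_k=\Pi_{\xi,k}$. So (14) is the anomaly equation. This proves **parts 2 and 3**, apart from identifying $m_2$ and $f_2$, which we do next.

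## 6. The gap and direct integration

Let $\Delta^\circ$ be the set of points considered in part 4. It is a smooth Zariski-open subset of the irreducible discriminant, so it is connected. Near the node, $\log y=\frac12\log P+\operatorname{artanh}(s/T)$. It follows that $a_D$ is a unit times the squared difference of the colliding branch points. Thus $a_D$ is a local equation for $\Delta^\circ$. Its sign is irrelevant, since $c_k=0$ for odd $k$.

**Step 1: one nodal curve at weak coupling.** Fix $T$ with simple roots, one of them at $x=x_*$ in $\mathbb D_1$. Take $P=q(z-z(m))P_1$, where $P_1\in\mathcal P_{2r-1}$ is nonzero at the roots of $T$. Put $x=x_*+q\zeta$ and $m=x_*+q\zeta_0$. The nearby branch points solve

$$\zeta^2=4c(\zeta-\zeta_0)+O(q)$$

for a constant $c\ne0$. For small $q$ they collide when $\zeta_0=c+O(q)$, at $\zeta=2c+O(q)$. This gives a point of $\Delta^\circ$ at weak coupling, with $C$ homologous to $A_1$.

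On the nodal curve, $A_1$ bounds a disc on which $y$ has winding number one. The zero of $y$ in this disc must lie over $m$. For nearby curves, the residue theorem gives

$$a_1=m+\frac1{2\pi i}\oint_Cx\,d\log y=m-a_D .$$

By part 1, $F_k^{\rm inst}$ is holomorphic here. The only singular term of (1) is $c_k\partial_{a_1}^{k-2}\log(a_1-m)$. This is the gap at this point, in the frame $L_A$.

Whenever $C$ is one of the A-cycles, the matrix $\partial a/\partial u$ is holomorphic and invertible at the node. Comparing with (15), we find that $m_2=c_2$ and that $f_2$ has no pole on $\Delta=0$. So $f_2$ is a polynomial. In 4d it is constant by homogeneity, since all coordinates have positive weight. This completes part 2, and proves part 4 for $k=2$.

**Step 2: all nodal curves.** Let $k\ge3$. Transport the A-cycles along a path in $\Delta^\circ$. The polar coefficients of $\mathcal F_k-c_k(d/da_D)^{k-2}\log a_D$ are holomorphic along $\Delta^\circ$, and vanish near the starting point. So they vanish along the whole path. The gap therefore holds at every point of $\Delta^\circ$, for at least one choice of A-cycles.

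**Step 3: all choices of the other cycles.** Fix a point of $\Delta^\circ$. Consider the complex Lagrangian systems of A-cycles that contain $C$ and whose period matrix is invertible at the nodal curve. They form a connected open subset of the Lagrangian Grassmannian of $C^\perp/C$. This subset contains all integral systems.

Locally these systems are parametrised as in Section 5, with $A_1=C$ and $\kappa_{1j}=0$. By (14), the $\kappa$-derivatives of $\mathcal F_k$ involve only $\Pi_j^+$ and $D_j$ for $j\ge2$. The contours $A_i$ and $B_j$, $j\ge2$, can be kept away from the node. By locality, these $\Pi^+_j$ and $D_j$ are holomorphic across $\Delta^\circ$. So the polar part of $\mathcal F_k$ does not depend on the choice. This proves **part 4**.

**Proof of part 5.** In 4d, the Taylor coefficients of $F_k^{\rm inst}$ are rational functions of $a$, homogeneous of negative degree. In 5d, consider real $a$ going to infinity along a generic ray. Each coefficient of $\mu(\lambda)$ is bounded by a constant times

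$$\prod_\alpha\exp\Big(|\lambda_\alpha|\big((r-1)|a_\alpha|-\sum_\beta|a_\alpha-a_\beta|\big)\Big).$$

This tends to zero for $\lambda\ne\emptyset$, because $\sum_\beta|a_\alpha-a_\beta|$ tends to infinity and is at least $r|a_\alpha|$. This proves the decay.

Consider two candidates for $\mathcal F_k$ with the same lower terms. Their difference is independent of $S$ by part 3, and has no pole by part 4. So it is a polynomial in $(u,P)$. Its lowest-order term in $P$, evaluated at $T=Y_\emptyset$, is a polynomial in the $z(a_\alpha)$ that tends to zero along all generic rays. It therefore vanishes. For odd $k$, zero is a candidate by induction, so $\mathcal F_k=0$. ∎

For $r=2$, the same uniqueness argument works within the families $P=q$ in 4d and $P=qz^2$ in 5d, with Laurent polynomials in $q$. So the direct integration procedure of [HK] for pure SU(2) and local $\mathbb P^1\times\mathbb P^1$ is valid to all orders.

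## 7. Proof of Theorem B

Now $\epsilon=0$, $\hbar=h^2$ and $P=q$. Let $\omega_{g,n}$ be the correlators of $(\Sigma,x,\log y\,dx,K_{L_A})$, in the conventions of [BCU], and let $F_g^{\rm TR}$ be its free energies. Put $\varsigma(t)=\sinh(t/2)/(t/2)$. We claim that

$$W_n=\prod_{i=1}^n\varsigma(h\partial_{x_i})\Big(\sum_gh^{2g}\frac{\omega_{g,n}}{dx_1\cdots dx_n}-\delta_{n2}\,\wp(x_1-x_2)\Big).\tag{16}$$

The right side satisfies (L1) and (L3), so by Lemma 1 it suffices to check (L2).

The stable $\omega_{g,n}$ are odd under $\sigma$ in each variable. Also $y\bar y=q$ and $K_{L_A}(p,p')+K_{L_A}(\sigma p,p')=\wp\,dx\,dx'$. Put $\phi=\sum t_jG(x-x_j)$ and $\Psi=e^\phi Y_+$. These identities give

$$\chi=e^{-\phi}\big(\Psi(p)+\Psi(\sigma p)\big).$$

We must show that this is regular at each branch point. This is a form of the higher loop equations of [DKPS]; here is a proof.

Inserting the two preimages of $x$ into the disconnected correlators defines two free-boson currents $J^1,J^2$. Call a field *regular* if its insertion is single-valued and holomorphic at the branch point, for arbitrary other insertions. The linear and quadratic loop equations say that $J^1+J^2$ and $J^1J^2$ are regular.

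Regular fields are closed under derivatives. They are also closed under operator products. Indeed, a correlator of two regular fields, times a power of $x-x'$, extends across the branch point by Hartogs' theorem. So all of $\mathcal W(\mathfrak{gl}_2)$ is regular.

By the free-field realisation of $\mathcal W_{1+\infty}$ [FKRW], this algebra contains the Taylor coefficients in $t$ of $\sum_{b=1,2}:\!\exp\int_{x-t/2}^{x+t/2}J^b\!:$. At $t=h$ this gives the regularity of $\Psi(p)+\Psi(\sigma p)$, and proves (16).

We use the variational formula [EO1, Theorem 5.1]. It says that if $\delta\omega_{0,1}$ is obtained by applying a contour functional to $K_{L_A}$, then $\delta F_g^{\rm TR}$ is the same functional applied to $\omega_{g,1}$. Adding a multiple of $dx$ to $\omega_{0,1}$ changes nothing. Hence

$$D_iF_g^{\rm TR}=\mathsf B_i(\omega_{g,1}/dx),\qquad q\partial_qF_g^{\rm TR}=\ell_1(\omega_{g,1}/dx).$$

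For $g\ge2$, the derivative corrections in (16) contribute to neither functional. By (8) and Proposition 5, $dF_{2g}=h^{2g}dF_g^{\rm TR}$. Both functions are homogeneous of degree $2-2g\neq0$ in $(a,\Lambda)$, so they are equal.

Denote the objects of the second spectral curve by $\vee$. For generic $a$, the zeros of $dx$ and $d\log y$ are simple and disjoint. Every pole of $d\log y$ is a pole of $dx$. Under these hypotheses, the $x$–$y$ swap formula holds for ordinary topological recursion [ABDKS, §2.3]. With our signs, its one-point case says that $\omega^\vee_{g,1}-\omega_{g,1}$ is exact.

By the variational formula, $F_g^\vee-F_g^{\rm TR}$ is therefore independent of $a$. By homogeneity it is a constant times $\Lambda^{2-2g}$. The zeros of $d\log y$ lie over those of $\partial T$, hence over $O$. There $d\log y$ and $K_{L_A}$ are holomorphic at $q=0$. So $F_g^\vee$ is bounded as $q\to0$, and so is $F_{2g}$. The constant is zero. ∎

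At $q=0$ the second spectral curve splits into two half Seiberg–Witten curves, by (11). So for $g\geq 2$ the perturbative free energy is twice that of the half curve. This recovers the conjecture of [BCU] proved by Hock [Ho].

## 8. Proof of Theorem C

Take $T=z^2+uz+w$ and $P=qz$. Translation of $x$ scales $(u,w,q)$ with weights $(1,2,3)$, so Theorem A applies for $w\ne0$. Up to a constant, the discriminant is

$$q^2\big(w(u^2-4w)^2-qu^3+36quw-27q^2\big).$$

The generic curve at $w=0$ is thus smooth.

Every monomial of $R$ has a factor vanishing at $0_+$, so the residue at $0_+$ in (5) can be dropped. By locality, the periods of $W_{1,k}\,dx$ are holomorphic across $w=0$. So are $\nabla_\eta\mathcal F_k$ and, by part 3, $\delta_\eta\mathcal F_k$.

The polar part of $\mathcal F_k$ in $w$ is therefore independent of $u$ and of the frame. By scaling, it is a polynomial in $q^2/w^3$. Subtract it, and call the result $\mathcal F_k^\circ$. Its restriction to $w=0$ is regular wherever $q(u^3+27q)\ne0$. It satisfies the anomaly equation by continuity, and the gap by Hartogs' theorem.

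It remains to identify this restriction. Fix $a_1=0$ by the period on a circle about $z=1$. This defines $u=-1+O(w,q)$ and the frame $L_A$ for small $(w,q)$. Apart from $q=0$, the discriminant there is a smooth curve $q+w+\dots=0$. Its node is at $z\approx-w$, and its vanishing cycle $C$ is homologous to $\pm A_1$.

On the sheet between $A_1$ and $C$ that contains $\infty_+$, we have $s\approx-(z+w)$ near $z=0$. This sheet therefore contains $0_-$, where $y\sim qz/w$. The residue theorem for $\delta\log y\,dx$ gives $da_D=\pm d\log(q/w)$. Since $a_D$ vanishes on the discriminant, $a_D=\pm\log(-q/w)$.

By parts 1 and 4 of Theorem A, the function

$$\mathcal F_k^\circ(L_A)-c_k(q\partial_q)^{k-2}\log(1+q/w)$$

is holomorphic in $(w,q)$ off the origin, and hence also at the origin. The two subtracted terms are functions of $q/w$ and of $q^2/w^3$. They contribute nothing to the coefficients of $q^dw^0$ with $d\ge1$, and the first is constant at $w=0$. So $\mathcal F_k^\circ(L_A)|_{w=0}$ equals $F_k^{\mathbb P^2}$ up to a constant.

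The same argument applies to $\nabla\mathcal F_2$. It shows that the term entering the anomaly equation is $F_2^{\mathbb P^2}$ plus a classical term linear in $\log q$. ∎
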